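\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\QQbar}{\overline{\bbQ}}
\newcommand{\PrePer}{\operatorname{PrePer}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\PGL}{\operatorname{PGL}}
\renewcommand{\labelenumi}{(\Alph{enumi})}
\numberwithin{equation}{section}

\title[Periodic points and class numbers]{Periodic points over number fields of bounded degree and class number}
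\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Morton and Silverman conjectured that the number of rational preperiodic points of a rational map over a number field $K$ is bounded in terms of the degrees of the map and of $K$. Zhang recently obtained a bound for $z^d+c$ with $d\ge4$ that is independent of $c$ but depends on $K$. We prove unconditional bounds that depend on $K$ only through its degree and class number. For any fixed polynomial $g$ of degree at least $4$, we bound in this way the prime factors of the rational periods of $g(z)+c$, and for $g$ of odd degree we bound the periods themselves. For $z^2+c$, we bound the number of preperiodic points in terms of the degree, the class number, and the number of primes whose exponent in the denominator of $c$ is not a multiple of $8$. These results follow from a theorem about arbitrary rational maps. The main tools are Faltings's theorem on subvarieties of abelian varieties and Ramsey theory for trees.
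\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $f\in K(z)$ have degree at least $2$. A point of $\bbP^1(K)$ is \textbf{preperiodic} if its forward orbit under $f$ is finite. It is \textbf{periodic}, with \textbf{period} $n$, if that orbit is a cycle of $n$ points. We write $\PrePer(f,K)$ for the set of $K$-rational preperiodic points, which is finite by a theorem of Northcott. Merel \cite{merel} bounded the torsion of elliptic curves over $K$ in terms of $[K:\bbQ]$, and the same uniformity is expected here.

\begin{conj}[Morton--Silverman \cite{ms94}]\label{conj:ubc}
The cardinality of $\PrePer(f,K)$ is bounded in terms of $\deg f$ and $[K:\bbQ]$.
\end{conj}

For quadratic polynomials, Poonen \cite{poonen} classified the possible preperiodic graphs over $\bbQ$, and Doyle \cite{doyle} did so over $\bbQ(\sqrt{-1})$ and $\bbQ(\sqrt{-3})$. Both classifications assume that long cycles do not occur. Doyle and Poonen \cite{dp} showed that, for $z^d+c$, bounding the periods is the only obstacle to Conjecture~\ref{conj:ubc}.

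Unconditional bounds are known in terms of the number of primes of bad reduction \cite{ms94,benedetto}, and Looper \cite{looper} obtained uniform bounds for polynomials over a fixed field from a consequence of Vojta's conjecture. (A proof of Vojta's conjecture has just been announced; see the account in \cite{announce}. We make no use of it.) Recently, Zhang \cite{zhang} bounded $\#\PrePer(z^d+c,K)$ independently of $c$, unconditionally, when $d\ge4$, and also when $d=3$ and $\sqrt{-3}\notin K$. For $d\ge4$ he shows that periodic points give rise to points on finitely many twisted Fermat curves over $K(\mu_d)$. The twists and their Mordell--Weil groups vary with $K$, and, as he points out, his bound is not uniform in $[K:\bbQ]$.

In this article we let $K$ vary. We write $\Cl(K)$ for its class group and set $h_e(K):=\#\Cl(K)[e]$, a divisor of the class number.

\begin{thm}\label{thm:families}
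Fix positive integers $D$ and $h$, and fix one of the families
\begin{alignat*}{2}
f_c(z)&=g(z)+c,\quad g\in\QQbar[z] \text{ of degree } d\ge4, &\qquad e&:=d-1;\\
f_c(z)&=z^{-d}+c,\quad d\ge2, & e&:=d+1.
\end{alignat*}
There is a constant $B$ with the following property. Let $K$ be a number field over which the family is defined, with $[K:\bbQ]\le D$ and $h_e(K)\le h$, and let $c\in K$.
\begin{enumerate}
\item Every prime dividing the period of a $K$-rational periodic point of $f_c$ is at most $B$.
\item If $d$ is odd, then every such period is at most $B$.
\item If $f_c(z)=z^d+c$ with $d\ge5$ odd, then $\#\PrePer(f_c,K)\le B$.
\end{enumerate}
\end{thm}

For quadratic polynomials, we show that the primes which divide the denominator of $c$ to an exponent divisible by $8$ may be ignored, however many of them there are.

\begin{thm}\label{thm:quadratic}
Fix $D,h\ge1$ and $s\ge0$. There is a constant $B$ such that $\#\PrePer(z^2+c,K)\le B$ whenever $[K:\bbQ]\le D$, $h_2(K)\le h$, and $c\in K$ has at most $s$ finite places $v$ with $v(c)<0$ and $8\nmid v(c)$.
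\end{thm}

The hypotheses on $K$ hold for infinitely many fields of the same degree. For example, genus theory gives $h_2(K)=1$ for every quadratic field with a single ramified prime, and $h_3(K)=1$ for a positive proportion of quadratic fields \cite{dh}.

Both theorems come from a statement about all rational maps. Throughout, a finite place $v$ of $K$ is identified with its valuation, normalized by $v(K^\times)=\bbZ$.

\begin{defn}
A finite place $v$ is \textbf{$e$-regular} for $f\in K(z)$ if either $f$ has potentially good reduction at $v$, or every cross-ratio of four distinct points in a single $K$-rational cycle of $f$ has valuation divisible by $e$.
\end{defn}

\begin{thm}\label{thm:main}
Fix $e\ge3$, $D,h\ge1$, and $s\ge0$. There is a constant $B=B(e,D,h,s)$ with the following property. Suppose that $[K:\bbQ]\le D$ and $h_e(K)\le h$. Let $f\in K(z)$ be a rational map, of any degree at least $2$, for which all but at most $s$ finite places are $e$-regular. Let $n$ be the period of a $K$-rational periodic point of $f$.
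\begin{enumerate}
\item Every prime factor of $n$ is at most $B$.
\item If $e$ is even, then $n\le B$.
\end{enumerate}
\end{thm}

These results fall short of Conjecture~\ref{conj:ubc}. They do not give a uniform bound for all quadratic polynomials over $\bbQ$, the dependence on the class group remains, and for odd $e$ we bound only the prime factors of the period. Our proof gives no explicit value of $B$. We return to these limitations at the end of \S\ref{sec:proofs}.

The starting point is Zhang's observation that differences of periodic points can have valuations in a fixed residue class at the bad primes, which permits a descent like that of Darmon and Granville \cite{dg}. At the good primes we use the dynamical units of Morton and Silverman \cite{ms95}. In \S\ref{sec:cycles} we combine the two to turn a long cycle into a large subset of $K$, indexed by a binary tree, whose differences at each level occupy few classes modulo $e$th powers.

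In \S\ref{sec:traces} we pass from $K$ to $\bbQ$ by taking traces on the Jacobian of one fixed curve. The use of Faltings's theorem to study points of bounded degree goes back to Abramovich--Harris \cite{ah} and Frey \cite{frey}, and Xarles \cite{xarles} applied it to squares in arithmetic progression. Frey's criterion requires a curve whose gonality is large compared with $D$. Our curve is independent of $D$ and may even have genus $1$, so we consider a whole array of points at once and determine when their traces can cancel. In \S\ref{sec:trees} we use Milliken's theorem to remove the twists, and we deal with cancellation by induction on $D$. The theorems above are deduced in \S\ref{sec:proofs}.

\section{Cycles and their reductions}\label{sec:cycles}

\subsection{Regular places}

We first check that almost every place is regular in the families of the introduction. For $z^d+c$ this is essentially the distance formula in \cite[\S2]{zhang}.

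\begin{lem}\label{lem:expand}
Let $Y$ be a finite set of $v$-integral elements of $K$, let $F$ be a permutation of $Y$, and let $m\ge1$. Suppose that $v(F(y)-F(y'))=v(y-y')-m$ for all distinct $y,y'\in Y$ with $v(y-y')>0$. Then $m\mid v(y-y')$ for all distinct $y,y'\in Y$.
\end{lem}

\begin{proof}
The sequence $v(F^j(y)-F^j(y'))$ is nonnegative, and it decreases by exactly $m$ at each step for as long as it is positive. It therefore reaches $0$ in steps of size $m$.
\end{proof}

\begin{prop}\label{prop:regular}
Let $d\ge2$, let $v\nmid d$ be a finite place of $K$, and let $c\in K$.
\begin{enumerate}
\item Let $g\in K[z]$ have degree $d$, with $v$-integral coefficients and unit leading coefficient. Then $v$ is $(d-1)$-regular for $g(z)+c$.
\item If $d=2$, and if $v(c)\ge0$ or $8\mid v(c)$, then $v$ is $4$-regular for $z^2+c$.
\item The place $v$ is $(d+1)$-regular for $z^{-d}+c$.
\end{enumerate}
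\end{prop}

\begin{proof}
If $v(c)\ge0$, each of the maps has good reduction. Assume that $v(c)<0$ and put $b:=-v(c)/d>0$. Fix a $K$-rational cycle of length at least $4$.

Let $f=g+c$. If $v(x)<-b$, then $v(f(x))=dv(x)<v(x)$, so the orbit of $x$ is unbounded. If $v(x)>-b$, then $v(f(x))=v(c)<-b$, with the same conclusion. Thus every point of the cycle has valuation $-b$, and $b\in\bbZ$. Choose $\beta\in K$ with $v(\beta)=-b$. In the coordinate $y=z/\beta$, the cycle consists of units and the map becomes
\[
\beta^{d-1}H(y),\qquad H(y):=\beta^{-d}f(\beta y).
\]
The polynomial $H$ has integral coefficients, and its reduction is a nonzero multiple of $y^d$ plus a constant. Since $v\nmid d$, we have $v(H(y)-H(y'))=v(y-y')$ for units $y,y'$ with the same reduction. Lemma~\ref{lem:expand} applies with $m=(d-1)b$. Cross-ratios do not depend on the coordinate, so (A) and (B) follow.

Now let $f=z^{-d}+c$. If $v(x)<b$, or if $x=\infty$, then $v(f(x))=v(c)$. If $v(x)>b$, then $f(x)=\infty$ or $v(f(x))<b$. Hence a cycle containing a point whose valuation is not $b$ lies in the forward invariant set $\{x: v(x)=v(c)\}$. On this set,
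\[
v(f(x)-f(x'))\ge v(x-x')-(d+1)v(c)>v(x-x')\qquad(x\ne x'),
\]
so such a cycle is a fixed point. Every point of our cycle therefore has valuation $b$. Choose $\beta\in K$ with $v(\beta)=b$. In the coordinate $y=z/\beta$ the map is $\beta^{-d-1}(y^{-d}+c\beta^d)$, and Lemma~\ref{lem:expand} applies with $m=(d+1)b$.
\end{proof}

\subsection{The trees attached to a cycle}

Give $\{0,1\}^k$ the lexicographic order. The \textbf{level} $\ell(\alpha,\beta)$ of a pair of distinct words is the first position at which they differ.

\begin{defn}
Fix $e\ge3$. An \textbf{$R$-tree of height $k$} in $K$ is an injective map $\alpha\mapsto y_\alpha$ from $\{0,1\}^k$ to $K$ such that, for each $j$, the differences
\[
y_\alpha-y_\beta\qquad(\alpha<\beta,\ \ell(\alpha,\beta)=j)
\]
lie in at most $R$ cosets of $K^{\times e}$. The tree is \textbf{flat} if the same $R$ cosets serve for every $j$.
\end{defn}

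\begin{prop}\label{prop:cycle_tree}
Let $K$, $f$, and $n$ be as in Theorem~\ref{thm:main}, and put $R:=e^{D+s}h$. Let $p$ be a prime and $k\ge1$.
\begin{enumerate}
\item If $p\mid n$ and $p>2^k$, then $K$ contains a flat $R$-tree of height $k$.
\item If $p^{k+1}\mid n$, then $K$ contains an $R$-tree of height $k$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S$ be the set of finite places that are not $e$-regular, and let
\[
K(S,e):=\{u\in K^\times/K^{\times e}: e\mid v(u)\text{ for all finite }v\notin S\}.
\]
This group is an extension of $\Cl(\calO_{K,S})[e]$ by $\calO_{K,S}^\times/\calO_{K,S}^{\times e}$. The group $\Cl(\calO_{K,S})$ is a quotient of $\Cl(K)$, and $\calO_{K,S}^\times$ is generated by $D+s$ elements. Hence $\#K(S,e)\le R$.

Write the cycle as $(x_i)_{i\in\bbZ/n\bbZ}$, with $f(x_i)=x_{i+1}$. After conjugating over $K$, we may assume that $x_0=\infty$. In case (A), let $\alpha\mapsto i(\alpha)$ be any injection of $\{0,1\}^k$ into the set of elements of order $p$ in $\bbZ/n\bbZ$. In case (B), set
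\[
i(\alpha):=\frac{n}{p^{k+1}}\Big(1+\sum_{j=1}^k\alpha_jp^j\Big).
\]
In both cases all the $i(\alpha)$ have the same order. For $\alpha\ne\beta$, the order of $i(\alpha)-i(\beta)$ is $p$ in case (A) and $p^{k+1-\ell(\alpha,\beta)}$ in case (B). Put $y_\alpha:=x_{i(\alpha)}\in K$. It suffices to prove that
\begin{equation}\label{eq:ratio}
\frac{y_\alpha-y_\beta}{y_{\alpha'}-y_{\beta'}}
\end{equation}
represents an element of $K(S,e)$ whenever $i(\alpha)-i(\beta)$ and $i(\alpha')-i(\beta')$ are nonzero and have the same order.

For distinct $\alpha,\beta,\gamma$, the quotient $(y_\alpha-y_\beta)/(y_\alpha-y_\gamma)$ is a cross-ratio of four points of the cycle, one of them $x_0$. Up to sign, \eqref{eq:ratio} is a product of at most two such quotients. This settles the regular places at which $f$ does not have potentially good reduction.

Suppose that $f$ has potentially good reduction at $v$. Let $\delta$ be the logarithmic chordal distance in a coordinate of good reduction, defined over a finite extension of $K_v$. Then
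\[
\delta(f(x),f(x'))\ge\delta(x,x')\quad\text{and}\quad\delta(x,x'')\ge\min\{\delta(x,x'),\delta(x',x'')\};
\]
see \cite{ms95} or \cite[Ch.~2]{silverman}. Going around the cycle, the first inequality shows that $\delta(x_i,x_j)$ depends only on $i-j$. The second then shows that it cannot decrease when $i-j$ is replaced by a multiple. It therefore depends only on the order of $i-j$. In particular $\delta(y_\alpha,x_0)$ is independent of $\alpha$, and
\[
v\Big(\frac{y_\alpha-y_\beta}{y_\alpha-y_\gamma}\Big)
=\delta(y_\alpha,y_\beta)+\delta(y_\gamma,x_0)-\delta(y_\alpha,y_\gamma)-\delta(y_\beta,x_0)
=\delta(y_\alpha,y_\beta)-\delta(y_\alpha,y_\gamma).
\]
The valuation of \eqref{eq:ratio} is thus $\delta(y_\alpha,y_\beta)-\delta(y_{\alpha'},y_{\beta'})=0$.
\end{proof}

\section{Arrays of points of bounded degree on a curve}\label{sec:traces}

In this section, $(e,e')$ is a pair of integers such that
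\begin{equation}\label{eq:pair}
e'=e\ge3,\qquad\text{or}\qquad e'=2\text{ and $e\ge4$ is even}.
\end{equation}
Let $C/\bbQ$ be the smooth projective model of $X^e+Y^{e'}=1$, let $O:=(0,1)\in C(\bbQ)$, and let $J$ be the Jacobian of $C$. In both cases
\[
\omega:=dX/Y^{e'-1}
\]
is a nonzero regular differential on $C$. It is the pullback of an invariant differential $\omega_J$ on $J$ under $P\mapsto[P-O]$.

We call a subset of $K$ \textbf{degenerate} if it has at most one element, or if there is a proper subfield of $K$ containing the cross-ratios of all its quadruples of distinct elements. This property is preserved by M\"obius transformations over $K$. The goal of the section is the following.

\begin{prop}\label{prop:array}
Fix $(e,e')$ as in \eqref{eq:pair}, and fix $D\ge1$. There is an integer $N$ with the following property. Let $[K:\bbQ]\le D$, and let $\calA,\calB\subset K^\times$ be finite sets with $\#\calB\ge N$ such that
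\begin{equation}\label{eq:array}
1-b/a\in K^{\times e}\quad\text{and}\quad b/a\in K^{\times e'}\qquad\text{for all }a\in\calA,\ b\in\calB.
\end{equation}
Then $\calA$ is a union of at most $N$ degenerate sets.
\end{prop}

\subsection{Limits of rational points}

Fix a nonprincipal ultrafilter on $\bbN$, and let $\Omega$ be the corresponding ultrapower of $\QQbar$. This is an algebraically closed field containing $\QQbar$. The words ``almost all'' refer to the ultrafilter. A sequence of $\QQbar$-points of a variety has a \textbf{limit}, which is an $\Omega$-point. The limit lies in a given closed subset defined over $\QQbar$ exactly when almost all of the terms do.

A subset of $\Omega^D$ is \textbf{internal} if it is an ultraproduct of subsets of $\QQbar^D$. Zariski closed sets are internal, and internal sets form a Boolean algebra. A countable family of internal sets with the finite intersection property has nonempty intersection. Consequently, if $V\subseteq\Omega^D$ is an irreducible variety defined over a countable field $k$, then every Zariski dense internal subset of $V$ contains a point that is generic over $k$.

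We use the following theorem of Faltings \cite{faltings}. Let $A$ be an abelian variety over $\bbQ$, and let $Z\subseteq A_{\QQbar}$ be an irreducible closed subvariety in which $Z\cap A(\bbQ)$ is Zariski dense. Then $Z$ is a translate of an abelian subvariety.

Let $\calD$ denote the $\Omega$-vector space of K\"ahler differentials of $\Omega$ over $\QQbar$.

\begin{lem}\label{lem:faltings}
Let $A/\bbQ$ be an abelian variety, let $T\in A(\Omega)$ be a limit of points of $A(\bbQ)$, and let $\eta_1,\dots,\eta_m$ be invariant differentials on $A$. If $T^*\eta_1,\dots,T^*\eta_m\in\calD$ are linearly dependent over $\Omega$, then they are linearly dependent over $\QQbar$.
\end{lem}

\begin{proof}
Let $Z$ be the irreducible subvariety of $A_{\QQbar}$ of which $T$ is a generic point. Almost all terms of the sequence defining $T$ lie in $Z\cap A(\bbQ)$. Hence $T$ lies in the Zariski closure of this set, and that closure must be $Z$. By Faltings's theorem, $Z$ is a translate of an abelian subvariety.

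The restrictions of the $\eta_i$ to $Z$ are translation invariant. If they are linearly independent over $\QQbar$, they are independent at every point of $Z$, and therefore over $\QQbar(Z)$. In characteristic $0$ the map $\Omega^1_{\QQbar(Z)/\QQbar}\otimes_{\QQbar(Z)}\Omega\to\calD$ is injective, so the $T^*\eta_i$ are then independent over $\Omega$.
\end{proof}

\subsection{Radicals of differences}

\begin{lem}\label{lem:radical}
Let $k\subset\Omega$ be algebraically closed. Let $F_1,F_2\subset\Omega$ be extensions of $k$ that are algebraically independent over $k$, and put $F:=F_1F_2$. Let $u,u'\in F_1\setminus k$ and $w,w'\in F_2\setminus k$.
\begin{enumerate}
\item The element $u-w$ is not an $e$th power in $F$.
\item If $(u-w)/(u'-w')$ is an $e$th power in $F$, then $u=\gamma(u')$ for some $\gamma\in\PGL_2(k)$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $F_1$ and $F_2$ are finitely generated over $k$. Write $F_i=k(V_i)$ with $V_i$ affine, so that $F=k(V_1\times V_2)$. By generic smoothness, we can shrink the $V_i$ so that $u,u',w,w'$ are smooth morphisms to $\bbA^1$. Then $u-w$ and $u'-w'$ are smooth morphisms from $V_1\times V_2$ to $\bbA^1$, so their divisors are reduced. These divisors are nonzero, because each of $u,u',w,w'$ has cofinite image. This proves (A).

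In (B), the divisor of the quotient has coefficients in $\{0,\pm1\}$ and is divisible by $e$, so the quotient is a unit on $V_1\times V_2$. By Rosenlicht's theorem \cite{rosenlicht}, every unit on a product of two irreducible varieties over $k$ is a product of units on the factors. Choose $y_1,y_2\in V_2(k)$ with $w'(y_1)\ne w'(y_2)$. Restricting to $V_1\times\{y_1\}$ and $V_1\times\{y_2\}$ and dividing, we obtain
\[
\frac{u-w(y_1)}{u-w(y_2)}=\kappa\,\frac{u'-w'(y_1)}{u'-w'(y_2)}
\]
for some $\kappa\in k^\times$. The right side is nonconstant, so $w(y_1)\ne w(y_2)$. Solving for $u$ gives (B).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:array}}

Suppose that for every $N$ there is a counterexample $(K_N,\calA_N,\calB_N)$. After passing to a subsequence and lowering $D$, we may assume that $[K_N:\bbQ]=D$ for all $N$. Number the embeddings of each $K_N$ into $\QQbar$, and identify $x\in K_N$ with its vector of conjugates $(x^{(1)},\dots,x^{(D)})$. Let $\calA,\calB\subset\Omega^D$ be the ultraproducts of the $\calA_N$ and the $\calB_N$. The set $\calB$ is infinite. Each of the $D$ coordinate functions is injective and nowhere zero on $\calA$, and likewise on $\calB$.

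Let $V$ be an irreducible component of positive dimension of the Zariski closure of $\calA$. We claim that
\begin{equation}\label{eq:claim}
\text{there are $r\ne r'$ and $\gamma\in\PGL_2(\Omega)$ such that $a^{(r)}=\gamma(a^{(r')})$ for all $a\in V$.}
\end{equation}
(When $D=1$, this says that no such $V$ exists.)

Assume the claim for the moment. Any four distinct points of $\calA\cap V$ then have the same cross-ratio in coordinates $r$ and $r'$. Write the internal set $\calA\cap V$ as an ultraproduct of subsets of the $\calA_N$. For almost all $N$, the cross-ratios of the $N$th subset lie in the proper subfield of $K_N$ on which the $r$th and $r'$th embeddings agree. The components of dimension $0$ give sets with a single element. The closure of $\calA$ has finitely many components, say $m$, so almost every $\calA_N$ is a union of $m$ degenerate sets. This is a contradiction once $N\ge m$. It remains to prove \eqref{eq:claim}.

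\smallskip
\noindent\emph{Step 1: A linear relation among traces.}
Let $W$ be a component of positive dimension of the Zariski closure of $\calB$. The internal sets $\calA\cap V$ and $\calB\cap W$ are dense in $V$ and $W$. In particular they are infinite, so every coordinate function is nonconstant on $V$ and on $W$. Let $k_0$ be a countable algebraically closed field over which $V$ and $W$ are defined, and put $M:=2D+1$. Choose successively
\[
a_1,\dots,a_M\in\calA\cap V\quad\text{and}\quad b_1,\dots,b_M\in\calB\cap W,
\]
each generic in $V$ or $W$ over the field generated by $k_0$ and the earlier choices.

Represent $a_i$ and $b_j$ by sequences of elements of $\calA_N$ and $\calB_N$. By \eqref{eq:array}, for each pair $(i,j)$ and each $N$ we may choose a point of $C(K_N)$ with $X^e=1-b_j/a_i$ and $Y^{e'}=b_j/a_i$. The limits of its conjugates are points $P_{ij}^{(r)}=(X_{ij}^{(r)},Y_{ij}^{(r)})\in C(\Omega)$, for $1\le r\le D$, with
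\[
\big(X_{ij}^{(r)}\big)^e=1-b_j^{(r)}/a_i^{(r)}\quad\text{and}\quad\big(Y_{ij}^{(r)}\big)^{e'}=b_j^{(r)}/a_i^{(r)}.
\]
The point $T_{ij}:=\sum_r[P_{ij}^{(r)}-O]\in J(\Omega)$ is a limit of traces, which lie in $J(\bbQ)$. Since $\omega_J$ is invariant,
\[
\theta_{ij}:=T_{ij}^*\omega_J=\sum_{r=1}^D\big(P_{ij}^{(r)}\big)^*\omega .
\]
The $M^2$ differentials $\theta_{ij}$ lie in the $\Omega$-span of the $2MD$ differentials $da_i^{(r)}$ and $db_j^{(r)}$. As $M^2>2MD$, they are linearly dependent over $\Omega$. Lemma~\ref{lem:faltings}, applied to the point $(T_{ij})$ of $J^{M^2}$, gives a relation
\begin{equation}\label{eq:relation}
\sum_{i,j}c_{ij}\theta_{ij}=0
\end{equation}
with $c_{ij}\in\QQbar$ not all zero. The points $a_i$ and $b_j$ are independent generic points over $k_0$, and this does not depend on their order. We may therefore assume that $c_{11}\ne0$.

\smallskip
\noindent\emph{Step 2: Isolating one trace.}
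Let $k$ be the algebraic closure of the field generated over $k_0$ by the coordinates of the $a_i$ and $b_j$ with $i,j\ge2$. Write $a:=a_1$ and $b:=b_1$. Let $F_1$ and $F_2$ be the algebraic closures of $k(a)$ and $k(b)$ in $\Omega$, and put $F:=F_1F_2$. Then $a$ and $b$ are generic in $V$ and $W$ over $k$, the fields $F_1$ and $F_2$ are algebraically independent over $k$, and no coordinate of $a$ or $b$ lies in $k$.

A vector space over an infinite field is not a finite union of proper subspaces. Hence there is a $k$-derivation $\partial$ of $F_1$ into itself with $\partial a^{(r)}\ne0$ for every $r$. Extend $\partial$ to a derivation of $\Omega$ that vanishes on $F_2$, and evaluate \eqref{eq:relation} on $\partial$. If $i\ge2$, the points $P_{ij}^{(r)}$ are defined over $F_2$, so $\theta_{ij}(\partial)=0$. If $i=1$ and $j\ge2$, they are defined over $F_1$, so $\theta_{1j}(\partial)\in F_1$. It follows that $\theta_{11}(\partial)\in F$.

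Write $(X_r,Y_r):=P_{11}^{(r)}$ and $t_r:=1-b^{(r)}/a^{(r)}=X_r^e$. Then
\begin{equation}\label{eq:sum}
\theta_{11}(\partial)=\sum_{r=1}^D\frac{\partial t_r}{e\,t_r\,Y_r^{e'-1}}\,X_r\ \in F.
\end{equation}
Here $\partial t_r=b^{(r)}\partial a^{(r)}/(a^{(r)})^2$ is a nonzero element of $F$. Also $Y_r\in F^\times$, because $Y_r^{e'}=b^{(r)}/a^{(r)}$ and both $F_1$ and $F_2$ are algebraically closed. Thus the coefficient of every $X_r$ in \eqref{eq:sum} lies in $F^\times$.

\smallskip
\noindent\emph{Step 3: Kummer theory.}
We have $X_r^e=(a^{(r)}-b^{(r)})/a^{(r)}$, and $a^{(r)}$ is an $e$th power in $F$. By Lemma~\ref{lem:radical}(A), $X_1\notin F$. Since $F$ contains the $e$th roots of unity, $e$th roots of elements of $F^\times$ that are distinct modulo $F^\times$ are linearly independent over $F$; they are eigenvectors for distinct characters of the Galois group. The term $r=1$ of \eqref{eq:sum} can therefore be cancelled only if $X_1/X_{r'}\in F$ for some $r'\ne1$. For this $r'$, the quotient
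\[
\frac{a^{(1)}-b^{(1)}}{a^{(r')}-b^{(r')}}
\]
is an $e$th power in $F$. Lemma~\ref{lem:radical}(B) gives $a^{(1)}=\gamma(a^{(r')})$ with $\gamma\in\PGL_2(k)$. As $a$ is generic over $k$, this relation, with its denominator cleared, holds on all of $V$. The numerator and denominator of $\gamma$ have no common zero, so \eqref{eq:claim} follows. \qed

\section{Trees in number fields of bounded degree}\label{sec:trees}

\subsection{A Ramsey theorem}

A \textbf{level embedding} is a strictly increasing map $\iota:\{0,1\}^m\to\{0,1\}^k$ for which there are $j_1<\dots<j_m$ with $\ell(\iota\alpha,\iota\beta)=j_{\ell(\alpha,\beta)}$ for all $\alpha\ne\beta$. Composing an $R$-tree with a level embedding gives an $R$-tree, which we call a \textbf{subtree}. A subtree of a flat tree is flat.

\begin{lem}\label{lem:ramsey}
Fix $m,R\ge1$. The following hold for all sufficiently large $k$.
\begin{enumerate}
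\item For every coloring of the pairs $\alpha<\beta$ in $\{0,1\}^k$ with $R$ colors, there is a level embedding of $\{0,1\}^m$ on whose image all pairs have the same color.
\item For every coloring of $\{0,1\}^k$ with $R$ colors, there is a level embedding of $\{0,1\}^m$ with monochromatic image.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the binary words of length at most $k$. A \emph{strong subtree with $m+1$ levels} is a family of such words $w_\alpha$, indexed by the binary words $\alpha$ of length at most $m$, such that the length of $w_\alpha$ depends only on the length of $\alpha$, and $w_{\alpha\epsilon}$ begins with $w_\alpha\epsilon$ for $\epsilon\in\{0,1\}$. The finite form of Milliken's theorem (\cite{milliken}; see also \cite[Ch.~3]{dk}) includes the following statement. If $k$ is large and the strong subtrees with two levels are colored with $R$ colors, then there is a strong subtree with $m+1$ levels within which they all have the same color.

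For (A), give a strong subtree $\{w,w_0,w_1\}$ the color of the pair obtained by padding $w_0$ and $w_1$ with zeros to length $k$. Apply Milliken's theorem, and for $\alpha\in\{0,1\}^m$ let $\iota\alpha$ be $w_\alpha$ padded with zeros. This is a level embedding. Any two of the words $w_\alpha$ with $\alpha\in\{0,1\}^m$, together with their longest common prefix, form a strong subtree with two levels, so all pairs in the image have one color.

For (B), color the pair $\alpha<\beta$ with the color of $\alpha$, apply (A) with $m+1$ in place of $m$, and restrict to the words beginning with $0$.
\end{proof}

\subsection{Bounding the height}

\begin{thm}\label{thm:trees}
Fix $e\ge3$ and $D,R\ge1$, and let $K$ range over the number fields of degree at most $D$.
\begin{enumerate}
\item The height of a flat $R$-tree in $K$ is bounded in terms of $e$, $D$, and $R$.
\item If $e$ is even, the height of any $R$-tree in $K$ is bounded in terms of $e$, $D$, and $R$.
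\end{enumerate}
\end{thm}

\begin{proof}
We treat both parts together, with $e':=e$ in (A) and $e':=2$ in (B). In the proof of (A), every tree below is flat. We use induction on $D$, for all $R$ at once.

Suppose that $K$ contains an $R$-tree of height $k$. At each level, number the permitted cosets from $1$ to $R$, using the same numbering at all levels in case (A). Color each pair with the number of the coset containing its difference. Lemma~\ref{lem:ramsey}(A) gives a $1$-tree $(y_\alpha)$ of height $k_1$, where $k_1\to\infty$ as $k\to\infty$. Let $\kappa_j\in K^\times/K^{\times e}$ be the class of its differences at level $j$.

Choose a value $q$ of this tree indexed by a word beginning with $01$, and a value $p$ indexed by a word beginning with $10$. Put $\mu(z):=(z-p)/(z-q)$. Let $x$ and $x'$ be values indexed by words beginning with $00$ and $11$, respectively. Then
\[
1-\frac{\mu(x')}{\mu(x)}=\frac{(x-x')(q-p)}{(x-p)(q-x')}
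\qquad\text{and}\qquad
\frac{\mu(x')}{\mu(x)}=\frac{(x-q)(p-x')}{(x-p)(q-x')}.
\]
All four factors of the first expression have class $\kappa_1$, so it is an $e$th power. The second has class $(\kappa_2/\kappa_1)^2$. It is an $e$th power in case (A), where $\kappa_1=\kappa_2$, and a square in case (B), where $e$ is even. Thus the sets $\calA:=\{\mu(x)\}$ and $\calB:=\{\mu(x')\}$, each with $2^{k_1-2}$ elements, satisfy \eqref{eq:array}.

If $k$ is large, Proposition~\ref{prop:array} shows that the values indexed by words beginning with $00$ are covered by $N$ degenerate sets, with $N$ depending only on $e$ and $D$. By Lemma~\ref{lem:ramsey}(B), one of these sets contains a subtree $(z_\alpha)$ of height $k_2$, where again $k_2\to\infty$ as $k\to\infty$. All cross-ratios of the $z_\alpha$ lie in a proper subfield $K'\subset K$. For $D=1$ this is already a contradiction, which starts the induction.

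Let $w$ be a value of $(z_\alpha)$ indexed by a word beginning with $1$. Let $\nu\in\PGL_2(K)$ send $w$ to $\infty$, and send two of the values indexed by words beginning with $0$ to $0$ and $1$. Then
\[
z'_\alpha:=\nu(z_{0\alpha})\qquad(\alpha\in\{0,1\}^{k_2-1})
\]
is $0$, $1$, or a cross-ratio of the $z_\alpha$, so it lies in $K'$. There is a constant $\lambda\in K^\times$ such that
\[
z'_\alpha-z'_\beta=\lambda\,\frac{z_{0\alpha}-z_{0\beta}}{(z_{0\alpha}-w)(z_{0\beta}-w)}.
\]
The factors in the denominator are differences at level $1$, and so have a fixed class. Hence $(z'_\alpha)$ is a $1$-tree in $K$.

We now view $(z'_\alpha)$ as a tree in $K'$. The kernel of
\[
K'^\times/K'^{\times e}\longrightarrow K^\times/K^{\times e}
\]
has at most $e^{D!}$ elements. Indeed, let $G$ be the Galois group of the Galois closure of $K/K'$. An element $u\in K^\times$ with $u^e\in K'$ defines a function $\sigma\mapsto\sigma(u)/u$ from $G$ to $\mu_e$, and this function determines $u$ up to a factor in $K'^\times$. It follows that $(z'_\alpha)$ is an $e^{D!}$-tree in $K'$, flat in case (A). Since $[K':\bbQ]<D$, the inductive hypothesis bounds $k_2$, and hence $k$.
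\end{proof}

\section{Periodic points over fields of bounded class number}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $R:=e^{D+s}h$, and let $k$ exceed the bounds given by Theorem~\ref{thm:trees} for $e$, $D$, and $R$. By Proposition~\ref{prop:cycle_tree}(A), every prime $p$ dividing $n$ is at most $2^k$. If $e$ is even, Proposition~\ref{prop:cycle_tree}(B) also gives $p^{k+1}\nmid n$, so $n$ divides $\prod_{p\le2^k}p^k$.
\end{proof}

To pass from periods to preperiodic points, we use the following result.

\begin{thm}[{Doyle--Poonen \cite[Thm.~1.8]{dp}}]\label{thm:dp}
Fix $d\ge2$ and $D,N\ge1$. As $K$ ranges over number fields of degree at most $D$ and $c$ ranges over $K$, the number of $K$-rational preperiodic points of $z^d+c$ whose orbits end in a cycle of length at most $N$ is bounded.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
There is a finite set of rational primes, depending only on the family, such that Proposition~\ref{prop:regular}(A) or (C) applies at every place of $K$ not lying above one of them. At most $D$ places lie above each prime. Hence the number of places that are not $e$-regular for $f_c$ is bounded independently of $K$ and $c$. We have $e\ge3$, and $e$ is even when $d$ is odd, so (A) and (B) follow from Theorem~\ref{thm:main}. Part (C) follows from (B) and Theorem~\ref{thm:dp}.
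\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
By Proposition~\ref{prop:regular}(B), at most $s+D$ finite places fail to be $4$-regular for $z^2+c$. Moreover $h_4(K)\le h_2(K)^2\le h^2$. Apply Theorem~\ref{thm:main}(B) with $e=4$, and then Theorem~\ref{thm:dp}.
\end{proof}

For the parameters covered by Theorem~\ref{thm:quadratic}, the hypothesis on periods in Doyle's classification can now be dropped, with finitely many exceptions.

\begin{cor}
Let $K$ be $\bbQ(\sqrt{-1})$ or $\bbQ(\sqrt{-3})$, and fix $s\ge0$. Consider the parameters $c\in K$ having at most $s$ finite places with $v(c)<0$ and $8\nmid v(c)$. For all but finitely many of them, the graph of $K$-rational preperiodic points of $z^2+c$ is one of those listed for $K$ in \cite[Thm.~1.4]{doyle}.
\end{cor}

\begin{proof}
The cited theorem applies whenever there is no $K$-rational point of period greater than $5$. By Theorem~\ref{thm:quadratic}, only finitely many periods $n$ occur for the parameters under consideration. For $n\ge6$, the dynatomic curve $X_1(n)$ is irreducible of genus greater than $2$ (see \cite[\S\S2, 4]{doyle}). By Faltings's theorem it has finitely many $K$-rational points, so each such $n$ occurs for only finitely many $c$.
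\end{proof}

\begin{rem}
Removing the class group from Theorem~\ref{thm:quadratic} is equivalent to proving Conjecture~\ref{conj:ubc} for all quadratic polynomials. Indeed, for any $c\in K^\times$, every valuation of $c$ is divisible by $8$ in $L:=K(c^{1/8})$, a field of degree at most $8[K:\bbQ]$. The case $s=0$ of the theorem therefore bounds $\#\PrePer(z^2+c,K)$ in terms of $[K:\bbQ]$ and $h_2(L)$ alone. The quantity $h_2(L)$ is unbounded as $c$ varies.
\end{rem}

\begin{rem}
The parity of $e$ matters at only one point. In a tree that is not flat, the second cross-ratio in the proof of Theorem~\ref{thm:trees} has class $(\kappa_2/\kappa_1)^2$ modulo $e$th powers. When $e$ is odd, every class has this form, and we obtain no point on a curve of positive genus. This is why, for $g(z)+c$ of even degree, our argument does not exclude periods that are high powers of a small prime.
\end{rem}

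\end{document}
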